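\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tS}{\widetilde{\mathcal{S}}}
\newcommand{\tL}{\widetilde{\mathcal{L}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title{\textbf{Local presentations of skein algebras of higher rank}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a simply connected semisimple group, and suppose the quantum parameter is not a root of unity. We show that the $G$-skein algebras of all compact oriented surfaces, closed ones included, are presented by copies of one finite list of generators and relations. Each copy lives on a subsurface whose size is bounded in terms of $G$ alone. For ${\rm SL}_n$, the knots obtained by closing braids with at most $n^2$ strands generate. For surfaces with boundary, relations of degree at most $(n+1)n^2$ suffice, apart from finitely many values of the parameter which do not depend on the surface. This quantizes the Procesi--Razmyslov theory of matrix invariants.
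\end{abstract}

\section{Introduction}

Let $G$ be a simply connected semisimple group, and let $\Sigma$ be a compact connected oriented surface. The {\it skein algebra} $\cS(\Sigma)$ is spanned by ribbon graphs in $\Sigma\times[0,1]$ colored by representations of the quantum group of $G$, modulo the relations that the Reshetikhin--Turaev functor gives inside balls. Two graphs are multiplied by stacking. The classical limit is the ring of functions on the $G$-character variety of $\Sigma$, and $G={\rm SL}_2$ gives the Kauffman bracket skein algebra.

For ${\rm SL}_2$, a description of $\cS(\Sigma)$ was asked for in \cite{Ki97} Problem 1.92 (J). Finite generation is due to Bullock \cite{Bu99}, and the smallest surfaces were treated in \cite{BP00}. Chen \cite{Ch22,Ch24} proved that, once the quantum integer $[2]$ is inverted, the presentation is {\it local}: on a planar surface each generator involves at most three punctures and each relation at most six. He gave a degree bound in positive genus in \cite{Ch24b}.

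Much less is known in higher rank. For ${\rm SL}_3$, finite generation was proved in \cite{FS22}, and presentations are obtained in \cite{PSA}. For general $G$ and a generic parameter, Baseilhac, Faitg and Roche \cite{BFR} showed that the algebra of each fixed surface with boundary is Noetherian and finitely generated. This leaves open whether the locality found for ${\rm SL}_2$ persists. For a transcendental parameter one can compare with the classical limit, one degree at a time. That comparison has a countable set of possible exceptions, and says nothing about a given algebraic value.

In this paper we prove locality for every $G$, every surface, and every parameter that is not a root of unity (Theorem \ref{thm:main}). For ${\rm SL}_n$ we find explicit generators, valid for all these parameters (Theorem \ref{thm:knots}). We also show that the classical degree bounds hold outside one finite set of parameters, which serves all surfaces with boundary (Theorem \ref{thm:degree}). We do not write the relations out, and the proof of Theorem \ref{thm:main} gives no numerical value for the size of the list.

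Section 2 recalls the classical theory. Section 3 sets up the algebras, gives their exchange relations and a chain condition, and derives the theorems. Three proofs are postponed to Section 4.

Throughout, $(\cdot,\cdot)$ is the usual pairing of weights, $e$ is a positive integer clearing its denominators, and $q=v^e$. Let $\Lambda$ be the principal ideal domain obtained from $\mathbb{Q}[v^{\pm1}]$ by inverting the cyclotomic polynomials $\Phi_k(v)$, $k\ge2$. We work over $\Lambda$. A presentation over $\Lambda$ remains one after any change of rings, so the results apply to every field of characteristic zero in which $v$ is $1$ or is not a root of unity. The surface of genus $g$ with $b$ boundary components is denoted by $\Sigma_{g,b}$.

\section{A review of the classical case}

Let $n\ge2$ and $N=n^2$. Let $T$ be the ring of conjugation invariants of $r$ generic $n\times n$ matrices $x_1,\ldots,x_r$ over $\mathbb{Q}$. Procesi \cite{Pr76} and Razmyslov \cite{Ra74} proved the following.

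(P1) The ring $T$ is generated by the traces of nonempty cyclic words. The ideal of relations is generated by
\begin{equation}\label{eq:fund}
\sum_{\sigma\in S_{n+1}}{\rm sgn}(\sigma)\prod_{(i_1\cdots i_k)\ \text{a cycle of}\ \sigma}{\rm tr}(w_{i_1}\cdots w_{i_k})=0,
\end{equation}
where $w_1,\ldots,w_{n+1}$ are nonempty words.

(P2) Each word $w$ of length $N$ equals, as a matrix, a homogeneous $T$-linear combination ${\rm red}(w)$ of shorter words. The traces of words of length at most $N$ generate $T$.

We shall need a bound for the relations. It is a formal consequence of these facts, and we include a proof for completeness.

\begin{prop}\label{prop:classical}
The relations among the traces of words of length at most $N$ are generated in degrees at most $(n+1)N$.
\end{prop}

\begin{proof}
Let $T'$ be the commutative ring defined by these generators and all their relations of degree at most $(n+1)N$. Then $T'\to T$ is bijective up to that degree. Call a word {\it short} if its length is less than $N$. Put $F=T'\langle x_1,\ldots,x_r\rangle$, and let $I\subset F$ be the ideal generated by the elements $\rho_w=w-{\rm red}(w)$, $|w|=N$.

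Let $P$ be the free $T'$-module on the short words. Make it a right $F$-module by setting $u\cdot x_i=ux_i$ if this word is short, and $u\cdot x_i={\rm red}(ux_i)$ otherwise. Let $\tau:P\to T'$ be $T'$-linear with $\tau(u)={\rm tr}(u)$, and put ${\rm Tr}(\alpha)=\tau(1\cdot\alpha)$ for $\alpha\in F$. The image of ${\rm Tr}(\alpha)$ in $T$ is the trace of $\alpha$.

Let $P_1$ be the $T'$-span of the elements $u\cdot\rho_wu'$ with $u,u'$ short. It contains $P\cdot\rho_w$ for each $w$. It is also an $F$-submodule, because for $|u'x_i|=N$,
$$u\cdot\rho_wu'x_i=(u\cdot\rho_w)\cdot\rho_{u'x_i}+u\cdot\rho_w\,{\rm red}(u'x_i).$$
Hence $P\cdot I\subset P_1$. The spanning elements of $P_1$ have degree less than $3N$, so $\tau$ kills them. Thus ${\rm Tr}$ descends to $F/I$, which is spanned over $T'$ by short words.

The identities ${\rm Tr}(\alpha\beta)={\rm Tr}(\beta\alpha)$ and (\ref{eq:fund}) are $T'$-multilinear. They hold for short words by degree, so they hold on $F/I$. By (P1), ${\rm tr}(w)\mapsto{\rm Tr}(w)$ defines a homomorphism $T\to T'$, and it is inverse to $T'\to T$.
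\end{proof}

For general $G$, classical bounds independent of $r$ come from Weyl's polarization theorem. That argument uses linear substitutions among the $x_i$, which do not survive quantization. We shall use embeddings of surfaces in their place.

\section{The ideal of relations}

\subsection{Notations and tools}

Let $U$ be Lusztig's form of the quantum group over $\Lambda$, and let $\mathcal{C}$ be the category of finite direct sums of Weyl modules $V_\lambda$. These are free over $\Lambda$. They stay simple over every residue field of $\Lambda$, so they coincide with the dual Weyl modules, and Weyl filtrations split. We use the following standard facts \cite{APW91,Lu93}.

(C1) $\mathcal{C}$ is a ribbon category, and ${\rm Hom}(V_\lambda,V_\mu)=\delta_{\lambda\mu}\Lambda$.

(C2) For weight vectors $x,y$, the braiding has the form
$$c(x\otimes y)=q^{({\rm wt}\,x,\,{\rm wt}\,y)}\,y\otimes x+\sum y'\otimes x',$$
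where in each summand ${\rm wt}\,y'={\rm wt}\,y+\alpha$ and ${\rm wt}\,x'={\rm wt}\,x-\alpha$ for some nonzero sum $\alpha$ of positive roots.

It follows that $c^{-1}(y\otimes x)$ is a unit times $x\otimes y$, plus terms $x'\otimes y'$ with weights shifted in the same way. Let ${\rm ht}$ be the linear function on weights that equals $1$ on the simple roots.

A {\it diagram} $\Delta$ is a finite ordered rooted forest, each node of which is either an {\it arch} or a {\it handle}. An arch owns one band $a$, and a handle owns two bands $a,b$. The {\it word} of a forest is the concatenation of the words of its trees. The word of a tree is
$$a\,W\,a\quad\text{if the root is an arch},\qquad a\,b\,W\,a\,b\quad\text{if the root is a handle},$$
where $W$ is the word of the forest below the root. Attach bands to the top edge of a rectangle in the order given by the word of $\Delta$, and call the resulting oriented surface $\Sigma_\Delta$. If $\Delta$ has $g$ handles and $p$ arches, then $\Sigma_\Delta\cong\Sigma_{g,p+1}$. We denote the number of bands by $r$, and number their feet $1,\ldots,2r$ from left to right.

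An {\it embedding} $\phi:\Delta\to\Delta'$ is an injection of nodes that preserves their kinds, such that erasing the other nodes from the word of $\Delta'$ leaves the word of $\Delta$. It gives an inclusion $\Sigma_\Delta\subset\Sigma_{\Delta'}$. We write $\phi_*$ for all induced maps, and call $\phi_*x$ a {\it translate} of $x$.

For objects $\vec X=(X_1,\ldots,X_r)$, put $[\vec X]=Y_1\otimes\cdots\otimes Y_{2r}$, where $Y_h$ is $X_i^*$ or $X_i$ according as $h$ is the left or the right foot of band $i$. Let
$$\cL_\Delta=\bigoplus_{\lambda_1,\ldots,\lambda_r}[V_{\lambda_1},\ldots,V_{\lambda_r}].$$
There is a canonical morphism $\iota:[\vec X]\to\cL_\Delta$. To define it, write ${\rm id}_{X_i}=\sum up$ with $u:V_\lambda\to X_i$ and $p:X_i\to V_\lambda$, and apply $u^*$ at the left foot and $p$ at the right foot. Under $\iota$, a morphism applied at a right foot may be replaced by its dual applied at the left foot. The product of $x\in[\vec X]$ and $y\in[\vec X']$ is
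\begin{equation}\label{eq:product}
\iota(x)\,\iota(y)=\iota\big(\beta(x\otimes y)\big),\qquad \beta:[\vec X]\otimes[\vec X']\to[X_1\otimes X_1',\ldots,X_r\otimes X_r'].
\end{equation}
Here $\beta$ is the composite of braidings that moves $Y'_h$ to the left past $Y_k$ whenever $h<k$, or $h=k$ is a left foot.

The $U$-module algebra $\cL_\Delta$ is the algebra of \cite{AGS95}. Placing an invariant vector on a coupon in the rectangle gives an algebra isomorphism
\begin{equation}\label{eq:skein}
\cL_\Delta^U\cong\cS(\Sigma_\Delta),
\end{equation}
under which (\ref{eq:product}) stacks $x$ over $y$. Over the fraction field this is known \cite{BBJ18,Co23,GJS23,BFR}. Over $\Lambda$ the map is onto, since the strands in each band can be fused and decomposed by (C1). It is injective because $\cL_\Delta^U$ is torsion-free.

Fix $V\in\mathcal{C}$ with a trivial summand, such that every $V_\lambda$ is a summand of a tensor power of $V$. For ${\rm SL}_n$, take $V=\Lambda\oplus V_0$ with $V_0$ the vector representation. For $\vec m\in\mathbb{N}^r$ let $\cL_{\vec m}=\iota[V^{\otimes m_1},\ldots,V^{\otimes m_r}]$. These submodules increase with $\vec m$ and exhaust $\cL_\Delta$. Since $\beta$ is invertible, $\cL_{\vec m}\cL_{\vec m'}=\cL_{\vec m+\vec m'}$. Put
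$$\tL_\Delta=\bigoplus_{\vec m}\cL_{\vec m}\,z_1^{m_1}\cdots z_r^{m_r},\qquad \tS_\Delta=\tL_\Delta^U,$$
with central variables $z_i$. The {\it degree} $m_1+\cdots+m_r$ counts the $V$-colored strands in the bands. Multiplying by the $z_i$ brings any finite set of terms to a common $\vec m$, so
\begin{equation}\label{eq:dehom}
\cS(\Sigma_\Delta)=\tS_\Delta/(z_1-1,\ldots,z_r-1).
\end{equation}

\subsection{Exchange relations}

Choose weight bases of $V^*$ and $V$. A {\it letter} is an element $t=\iota(f\otimes x)z_i$, where $f,x$ are basis vectors placed at the two feet of band $i$. The letters generate $\tL_\Delta$.

Let $\omega(t)\in\mathbb{Q}^{2r}$ have the entries ${\rm ht}({\rm wt}f)$ and ${\rm ht}({\rm wt}\,x)$ at these two feet, and $0$ elsewhere. Put
$$\rho(t)=\big({\rm ht}({\rm wt}f),\,-{\rm ht}({\rm wt}\,x)\big).$$
Tuples are always compared lexicographically. List the letters band by band, in the order of the left feet. Within a band list them so that $\rho$ is non-increasing, in the same way for every band.

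The {\it content} of a word in the letters is the vector $\kappa$ recording the multiplicity of each letter. Extend $\omega$ additively to contents, and write
$$\kappa\prec\kappa'\quad\text{if}\quad(\omega(\kappa),\kappa)<(\omega(\kappa'),\kappa').$$
This total order is preserved by adding a fixed content. It is also preserved by embeddings, which only insert zero coordinates.

\begin{prop}\label{prop:exchange}
For any two letters $t,t'$ there is a unit $u\in\Lambda$ such that $tt'-u\,t't$ is a linear combination of two-letter words whose contents are greater than that of $tt'$.
\end{prop}

Consequently, two words with the same content agree up to a unit, modulo words of the same degree and greater content. Triangular relations of this kind are used for quantized coordinate rings in \cite{BG02} Section I.8, and for a fixed surface in \cite{BFR}. We need the order to be compatible with all embeddings at once.

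\subsection{A chain condition}

Let $Y$ be a finite set, with a diagram $\Delta_y$ and a degree $d_y$ assigned to each $y\in Y$. Consider the graded free left modules
$$E_\Delta=\bigoplus_{y\in Y}\ \bigoplus_{\phi:\Delta_y\to\Delta}\tL_\Delta\,\epsilon_{y,\phi},\qquad\deg\epsilon_{y,\phi}=d_y,\qquad\psi_*\epsilon_{y,\phi}=\epsilon_{y,\psi\phi}.$$
A {\it subsystem} of $E$ is a collection of graded submodules $N_\Delta\subset E_\Delta$, one for each diagram, which is closed under translation.

\begin{prop}\label{prop:acc}
Every ascending chain of subsystems of $E$ stabilizes.
\end{prop}

The proof follows the method of well-quasi-orders, which goes back to Cohen \cite{Co67} and was developed in \cite{SS17,NR19}. Kruskal's theorem was used in this way in \cite{Ba15}.

We let $U$ act on $E$ in one of two ways. Either all $\epsilon_{y,\phi}$ are invariant, or $E_\Delta=\tL_\Delta\otimes X$ for a fixed $X\in\mathcal{C}$. In the second case $Y$ is a basis of $X$ and each $\Delta_y$ is empty.

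\begin{cor}\label{cor:finite}
Let $M_\Delta\subset E_\Delta^U$ be graded $\tS_\Delta$-submodules, closed under translation. Then there is a finite set of homogeneous elements of these modules whose translates generate every $M_\Delta$ over $\tS_\Delta$.
\end{cor}

\begin{proof}
We use Hilbert's averaging argument. By Proposition \ref{prop:acc}, the subsystem generated by all the $M_\Delta$ is generated by a finite set $Z$ of their homogeneous elements. So each $m\in M_\Delta$ is a sum $\sum l_jm_j$, with $l_j\in\tL_\Delta$ and $m_j$ a translate of an element of $Z$.

Let $\mathcal{R}$ be the projection onto the invariants, which exists by (C1). As $m_j$ is invariant, $l\mapsto lm_j$ is $U$-linear and therefore commutes with $\mathcal{R}$. Hence $m=\mathcal{R}(m)=\sum\mathcal{R}(l_j)m_j$.
\end{proof}

\subsection{Generators for ${\rm SL}_n$}\label{sec:knots}

In this subsection $G={\rm SL}_n$, and $\Delta$ is a single path. Every surface with boundary arises in this way. All left feet now precede all right feet, so the rectangle can be redrawn with the left feet on one side and the right feet on the opposite side.

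Given $\vec m$ with sum $m$, an $m$-strand braid in the rectangle can be {\it closed} by running $m_i$ parallel strands through band $i$. We color all strands by $V_0$. Call a braid word {\it split} if its closure has a nonempty proper union of components that passes over the other components at every crossing between them. The closure of a split braid is the product of the closures of two braids with fewer strands.

Let $H_m$ be the Hecke algebra over $\Lambda$, with $T_i-T_i^{-1}=q-q^{-1}$, and let $D\subset H_m$ be the span of the split braids. For each permutation $\sigma$ whose closure is connected, fix a reduced word and a base point at the start of a strand. Let $K_\sigma$ be the braid in which, following the closure from the base point, each crossing is first met as an overpass.

\begin{prop}\label{prop:hecke}
The quotient $H_m/D$ is spanned by the $K_\sigma$. The automorphism $\theta:T_i\mapsto-T_i^{-1}$ of $H_m$ preserves $D$, and acts on $H_m/D$ as a scalar $\pm1$.
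\end{prop}

The next proof quantizes Razmyslov's argument with the sign character \cite{Ra74}.

\begin{thm}\label{thm:knots}
The ${\rm SL}_n$-skein algebra of $\Sigma_\Delta$ is generated by the closures of the braids $K_\sigma$ with at most $n^2$ strands. The same knots generate the skein algebra of any surface obtained by capping boundary components of $\Sigma_\Delta$ with disks.
\end{thm}

\begin{proof}
Each $V_\lambda$ is a summand of a tensor power of $V_0$. So by (\ref{eq:skein}), $\cS(\Sigma_\Delta)$ is spanned by the closures of elements of ${\rm End}_U(V_0^{\otimes m})$, for all $\vec m$.

All nonzero quantum integers are units of $\Lambda$. Hence $H_m$ is a product of matrix algebras indexed by the partitions of $m$, and $\theta$ transposes the partitions. By quantum Schur--Weyl duality \cite{Ji86}, the assignment $T_i\mapsto q^{1/n}c_i$, with $c_i$ the $i$-th braiding, maps $H_m$ onto ${\rm End}_U(V_0^{\otimes m})$. Its kernel $J$ is the sum of the blocks with more than $n$ rows.

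Suppose $m>n^2$. Every partition of $m$ has more than $n$ rows or more than $n$ columns, so $H_m=J+\theta(J)$. By Proposition \ref{prop:hecke}, $\theta(J)\subset J+D$, and therefore $H_m=J+D$. Thus every closure on $m$ strands is a combination of products of smaller closures.

For $1\le m\le n^2$, the same holds modulo the closures of the $K_\sigma$. Induction on $m$ proves the first assertion. The second follows because capping induces a surjection of skein algebras.
\end{proof}

\subsection{The presentation}

For closed surfaces we use special diagrams. Let $\Theta_0$ be empty. Let $\Theta_g$ consist of an arch, below which stand $\Theta_{g-1}$ and then a single handle. Then $\Sigma_{\Theta_g}\cong\Sigma_{g,g+1}$, and each boundary component runs along the bands of at most three nodes, namely two consecutive arches and one handle. Capping all of them gives $\Sigma_{g,0}$.

Given elements $s_y\in\cS(\Sigma_{\Delta_y})$, we use a symbol $s_{y,\phi}$ for each translate $\phi_*s_y$. A {\it relation on} $\Delta'$ is a noncommutative polynomial in the symbols $s_{y,\phi}$ with $\phi:\Delta_y\to\Delta'$. Its translate by $\psi$ is obtained by replacing each $\phi$ with $\psi\phi$.

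\begin{thm}\label{thm:main}
For each $G$ there are finitely many elements $s_y\in\cS(\Sigma_{\Delta_y})$ and two finite lists of relations $\mathfrak{R},\mathfrak{R}'$, with the following properties.
\begin{enumerate}
\item[\rm(a)] For every diagram $\Delta$, the algebra $\cS(\Sigma_\Delta)$ is presented by the generators $s_{y,\phi}$, $\phi:\Delta_y\to\Delta$, and all translates to $\Delta$ of the members of $\mathfrak{R}$.
\item[\rm(b)] For every $g$, a presentation of $\cS(\Sigma_{g,0})$ is obtained from that of $\cS(\Sigma_{\Theta_g})$ by adding certain translates of members of $\mathfrak{R}'$.
\end{enumerate}
In particular, the skein algebra of every compact connected oriented surface has a finite presentation in which each generator and each relation is supported on a subsurface of Euler characteristic at least $-c$, where $c$ depends only on $G$.
\end{thm}

\begin{proof}
(a) Apply Corollary \ref{cor:finite} to the ideals $(\tS_\Delta)_+\subset\tL_\Delta$ spanned by the elements of positive degree. We obtain finitely many homogeneous elements $s_y\in\tS_{\Delta_y}$ of positive degrees $d_y$, whose translates generate each $(\tS_\Delta)_+$ as a left ideal. By induction on the degree, they generate $\tS_\Delta$ as an algebra.

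Form $E$ from these $\Delta_y$ and $d_y$, with invariant basis elements. Let $M_\Delta$ be the kernel of
$$E_\Delta^U=\bigoplus_{y,\phi}\tS_\Delta\,\epsilon_{y,\phi}\longrightarrow\tS_\Delta,\qquad\epsilon_{y,\phi}\mapsto\phi_*s_y.$$
By Corollary \ref{cor:finite}, all the $M_\Delta$ are generated by the translates of finitely many homogeneous elements $\sum a_{y,\phi}\epsilon_{y,\phi}$. In each of them, write the coefficients $a_{y,\phi}$ as homogeneous polynomials in the generators, and replace $\epsilon_{y,\phi}$ by $s_{y,\phi}$. This gives a finite list $\mathfrak{R}_0$ of relations.

Let $F$ be the free algebra on the symbols $s_{y,\phi}$ for $\Delta$, and let $K$ be the kernel of $F\to\tS_\Delta$. We have $F_+=\bigoplus Fs_{y,\phi}$, so $F_+/KF_+=E_\Delta^U$ and $K/KF_+=M_\Delta$. Hence $K$ is the sum of $KF_+$ and the left ideal generated by the translates of $\mathfrak{R}_0$. By induction on the degree, these translates generate $K$ as a two-sided ideal.

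Finally, each $z_i$ is a translate from a diagram with one node, where it can be written in the generators. Let $\mathfrak{R}$ consist of $\mathfrak{R}_0$ and the relations $z_i-1$ on these one-node diagrams. Then (a) follows from (\ref{eq:dehom}).

(b) Let $\mathcal{A}_\Delta$ be the skein module of graphs in $\Sigma_\Delta\times[0,1]$ with two free ends colored by $V$, one incoming and one outgoing. The ends lie on the bottom face, near a base point of the rectangle. Stacking on top makes $\mathcal{A}_\Delta$ a left $\cS(\Sigma_\Delta)$-module. Fusing the strands in each band shows that it is a quotient of $(\tL_\Delta\otimes V\otimes V^*)^U$. By Corollary \ref{cor:finite}, there are finitely many elements $a_1,\ldots,a_l$ whose translates generate every $\mathcal{A}_\Delta$.

For $a\in\mathcal{A}_\Delta$, let ${\rm cl}(a)$ be the result of joining the two ends by a short arc. For a boundary component $B$, let ${\rm cl}_B(a)$ be the result of joining them by an arc that crosses the rectangle to $B$, goes around $B$, and comes back. Both arcs lie below the rest of the graph, so ${\rm cl}$ and ${\rm cl}_B$ are maps of left modules.

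By general position, the kernel of $\cS(\Sigma_{\Theta_g})\to\cS(\Sigma_{g,0})$ is spanned by the differences caused by sliding a strand across a capping disk. Every color is a sum of summands of powers of $V$, so it suffices to slide strands colored by $V$. Pull a finger of such a strand down along $B\times[0,1]$, and then along the bottom face to the base point. This shows that the difference has the form $\pm({\rm cl}(a)-{\rm cl}_B(a))$. Conversely, all these elements lie in the kernel. So the kernel is generated, even as a left ideal, by the elements
\begin{equation}\label{eq:cap}
{\rm cl}(\phi_*a_j)-{\rm cl}_B(\phi_*a_j).
\end{equation}

The element (\ref{eq:cap}) is a translate from the subdiagram formed by the image of $\phi$ and the at most three nodes along $B$. Up to isomorphism there are finitely many possibilities for this subdiagram together with $j$, $\phi$ and $B$. For each of them, write (\ref{eq:cap}) as a polynomial in the generators of the subdiagram. These polynomials form $\mathfrak{R}'$.
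\end{proof}

At $v=1$ the braiding is the flip, and $\tS_\Delta$ becomes a commutative graded algebra $S_r$ that depends only on $r$. It is the ring of invariants in the $r$-th tensor power of the Rees algebra of $\mathbb{Q}[G]$.

\begin{thm}\label{thm:degree}
Suppose that every $S_r$ has a presentation, as an associative algebra, with generators of degree at most $a$ and relations of degree at most $b$, where $b\ge a$. Then there is $f\in\mathbb{Q}[v]$ with $f(1)\ne0$, independent of the surface, such that over $\Lambda[1/f]$ the lists in Theorem {\rm\ref{thm:main}(a)} can be chosen with generators of degree at most $a$ and relations of degree at most $b$.

For $G={\rm SL}_n$ one may take $a=n^2$ and $b=(n+1)n^2$.
\end{thm}

\begin{proof}
Put $t_j(\Delta)={\rm Tor}_j^{\tS_\Delta}(\Lambda,\Lambda)$. For a presentation $\tS_\Delta=F/K$ with $F$ free, we have $t_1=(\tS_\Delta)_+/(\tS_\Delta)_+^2$ and an exact sequence
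\begin{equation}\label{eq:tor}
0\to t_2\to K/(F_+K+KF_+)\to F_+/F_+^2.
\end{equation}
By the proof of Theorem \ref{thm:main}, $t_1$ and $t_2$ vanish above a degree that does not depend on $\Delta$.

Compute $t_j$ with the reduced bar complex. Its component of multidegree $\vec m$ is a complex of free $\Lambda$-modules of finite rank. It depends only on $\vec m$ and on the subdiagram of the nodes where $\vec m$ does not vanish. Hence, as $\Delta$ ranges over all diagrams, only finitely many different nonzero components of $t_1$ and $t_2$ occur.

Let $Q$ be a component of $t_1$ of degree greater than $a$, or a component of $t_2$ of degree greater than $b$. By the universal coefficient theorem, $Q/(v-1)Q$ embeds in the corresponding component for $S_r$, which is zero. So $Q$ is killed by a polynomial that does not vanish at $1$. Let $f$ be the product of these finitely many polynomials.

Now invert $f$. As generators, take bases of the components of $\tS_\Delta$ of degrees $1,\ldots,a$ whose multidegree is nonzero on every node of $\Delta$. These form a finite list, and their translates generate. By (\ref{eq:tor}), the ideal $K$ is generated in degrees at most $b$, again by the translates of a finite list. It remains to add the relations $z_i-1$, which have degree one.

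For ${\rm SL}_n$ we have $S_r=T[z_1,\ldots,z_r]/(\det x_i-z_i^n)$. The stated values follow from (P2) and Proposition \ref{prop:classical}, since the commutators of the generators have degree at most $2n^2$.
\end{proof}

\begin{rmk}
\rm At the finitely many zeros of $f$, the degrees of the relations are still bounded independently of the surface, by Theorem \ref{thm:main}. We do not know whether $f$ can be taken to be $1$. The proof of Corollary \ref{cor:finite} uses semisimplicity, and we make no claim at nontrivial roots of unity.
\end{rmk}

\section{Proofs for some statements in Section 3}

\begin{proof}[Proof of Proposition \ref{prop:exchange}]
Put $W=V^*\otimes V$. For a basis tensor whose factors are placed at given feet, let $\omega$ record the total height at each foot. Suppose a braiding moves a factor at foot $h$ to the left past a factor at foot $k>h$. By (C2), each correction term raises the entry of $\omega$ at $h$ and changes no earlier entry. So this braiding is a unit times the flip, modulo terms with greater $\omega$. The same is true of its inverse.

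Suppose first that $t,t'$ belong to different bands. By (\ref{eq:product}), the multiplication maps on $W\otimes W$ in the two orders are $\iota\beta$ and $\iota\beta'$. Both $\beta$ and $\beta'$ are composites of braidings of the kind just described, and they have the same target. Now $\iota\beta=\iota\beta'\circ(\beta'^{-1}\beta)$. The map $\beta'^{-1}\beta$ sends $t\otimes t'$ to a unit times $t'\otimes t$, plus basis tensors with greater $\omega$. This is the required relation.

Suppose next that $t,t'$ belong to the same band, and come from $f\otimes x$ and $f'\otimes x'$. The assertion is symmetric in $t,t'$, so assume $\rho(t)\ge\rho(t')$. Put
$$\gamma=1\otimes c_{V,V^*}\otimes1,\qquad c=c_{V,V},\qquad c^*=c_{V^*,V^*}.$$
The last of these is the dual of $c$. The multiplication on $W\otimes W$ is $\mu=\iota(c^*\otimes1)\gamma$. Since $\iota(c^*\otimes1)=\iota(1\otimes c)$, we get
$$\mu=\iota(1\otimes c)\gamma=\mu\circ\gamma^{-1}\big((c^*)^{-1}\otimes c\big)\gamma.$$
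The maps $\gamma^{\pm1}$ are flips up to units, modulo terms with greater $\omega$, and $(c^*)^{-1}\otimes c$ preserves $\omega$. Therefore, modulo words with greater $\omega$, the word $tt'$ equals a unit times $t't$ plus a combination of words $\tilde t'\tilde t$ with the same $\omega$. By (C2), the letter $\tilde t$ comes from a basis tensor $\tilde f\otimes\tilde x$ with
$${\rm wt}\tilde f={\rm wt}f+\alpha,\qquad{\rm wt}\,\tilde x={\rm wt}\,x-\alpha',$$
where $\alpha,\alpha'$ are sums of positive roots, not both zero. Thus $\rho(\tilde t)>\rho(t)\ge\rho(t')$, and $\tilde t$ is listed before both $t$ and $t'$. Hence the content of $\tilde t'\tilde t$ is greater than that of $tt'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:acc}]
A {\it monomial} on $\Delta$ is a triple $\fm=(y,\phi,\kappa)$, where $\phi:\Delta_y\to\Delta$ is an embedding and $\kappa$ is a content. There are finitely many in each degree. Order them first by a fixed order on $Y$, then lexicographically by the positions of the nodes in the image of $\phi$, and then by $\prec$. This order is preserved by translation and by adding a fixed content.

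For each $\fm$, choose a word of content $\kappa$, and let $t^\fm$ be its product with $\epsilon_{y,\phi}$. Let $E_{\succ\fm}$ be the span of all products of a word and a basis element that have the same degree as $\fm$ and a greater monomial. By Proposition \ref{prop:exchange}, another choice of word changes $t^\fm$ only by a unit, modulo $E_{\succ\fm}$. For a subsystem $N$, define an ideal of $\Lambda$ by
$$\fa(N,\fm)=\{a\in\Lambda\colon at^\fm\in N_\Delta+E_{\succ\fm}\}.$$
Say that $\fm$ {\it divides} $\fm'$ if $\fm'=(y,\psi\phi,\psi_*\kappa+\kappa')$ for some embedding $\psi$ and some content $\kappa'$. We need three facts.

(i) If $\fm$ divides $\fm'$, then $\fa(N,\fm)\subset\fa(N,\fm')$.

Indeed, apply $\psi_*$ and multiply on the left by a word of content $\kappa'$. This preserves $N$ and sends $E_{\succ\fm}$ into $E_{\succ\fm'}$. It sends $t^\fm$ to a unit times $t^{\fm'}$, modulo $E_{\succ\fm'}$.

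(ii) If $N\subsetneq N'$, then $\fa(N,\fm)\subsetneq\fa(N',\fm)$ for some $\fm$.

Fix a diagram and a degree in which $N$ and $N'$ differ. Take the greatest $\fm$ of that degree for which some $x\in N'_\Delta\setminus N_\Delta$ lies in $at^\fm+E_{\succ\fm}$ with $a\in\Lambda$. Then $a\in\fa(N',\fm)$. If $a$ belonged to $\fa(N,\fm)$, we could subtract an element of $N_\Delta$ and obtain an element of $N'_\Delta\setminus N_\Delta$ in $E_{\succ\fm}$. But $E_{\succ\fm}$ is either zero or equal to $\Lambda t^{\fm^+}+E_{\succ\fm^+}$, where $\fm^+$ is the next monomial. This contradicts the choice of $\fm$.

(iii) Every infinite sequence of monomials, on arbitrary diagrams, has an infinite subsequence in which each term divides the next.

To see this, turn $\Delta$ into a tree by adding a root with label $y$. Label every other node by its kind, by its preimage under $\phi$ if it has one, and by the multiplicities in $\kappa$ of the letters of its bands. Compare the multiplicities coordinatewise, and all other data by equality. By Dickson's lemma, the labels are well-quasi-ordered.

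Kruskal's theorem \cite{Kr60} states that finite ordered rooted trees with well-quasi-ordered labels are well-quasi-ordered under homeomorphic embeddings that preserve the left-to-right order and do not decrease labels. Such an embedding preserves and reflects the ancestor relation, so it restricts to an embedding $\psi$ of diagrams. The labels force $\psi\phi=\phi'$, and they show that the first monomial divides the second. This proves (iii).

Now suppose $N_1\subsetneq N_2\subsetneq\cdots$. By (ii), choose $\fm_k$ with $\fa(N_k,\fm_k)\subsetneq\fa(N_{k+1},\fm_k)$. By (iii), choose $k_1<k_2<\cdots$ such that $\fm_{k_j}$ divides $\fm_{k_{j+1}}$ for all $j$. Then (i) gives
$$\fa(N_{k_j},\fm_{k_j})\subsetneq\fa(N_{k_j+1},\fm_{k_j})\subset\fa(N_{k_{j+1}},\fm_{k_{j+1}}).$$
This is an infinite strictly ascending chain of ideals of $\Lambda$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hecke}]
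For each $\sigma\in S_m$, take a reduced word and choose the signs of its crossings arbitrarily. The resulting braid equals $T_\sigma$ plus terms of smaller length, so these braids form a basis of $H_m$. If the closure of $\sigma$ is disconnected, choose the signs so that one component lies over the others. Otherwise choose $K_\sigma$. This proves the first assertion.

The map $\theta$ sends a braid word with $\ell$ crossings to $(-1)^\ell$ times the word with all crossings switched. Switching all crossings of a split braid gives a split braid, with the two layers exchanged. Hence $\theta(D)=D$.

Let $\overline K_\sigma$ be $K_\sigma$ with all crossings switched. We claim that $\overline K_\sigma\equiv K_\sigma$ modulo $D$. The argument uses descending diagrams, as in \cite{LM87}. Parametrize the closed curve by $[0,1]$, starting at the base point, so that each crossing is visited at two times $s<t$. Switch the crossings one at a time, in increasing order of $t$. By the Hecke relation, the switch at $(s,t)$ changes the braid by $\pm(q-q^{-1})$ times the braid in which that crossing is smoothed.

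The closure of the smoothed braid has two components: $C_1$, traced during $[s,t]$, and $C_2$, traced during the remaining time. Consider a crossing between them.
\begin{itemize}
\item If $C_2$ visits it before time $s$, then its second visit occurs before $t$. It has already been switched, so the later strand, which belongs to $C_1$, is on top.
\item If $C_2$ visits it after time $t$, then it has not been switched. The earlier strand, which again belongs to $C_1$, is on top.
\end{itemize}
So $C_1$ lies over $C_2$, and the smoothed braid is split. This proves the claim.

It follows that $\theta(K_\sigma)\equiv{\rm sgn}(\sigma)K_\sigma$ modulo $D$. The bands define a fixed permutation $\pi$ of the $m$ strands, and the closure of $\sigma$ is connected exactly when $\pi\sigma$ is an $m$-cycle. All such $\sigma$ have the same sign, so $\theta$ is a scalar on $H_m/D$.
\end{proof}

\end{document}
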